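# Unfolding and short cycles in Artin complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the short cycles across a separating edge in the Artin complex of an arbitrary Artin group. If the edge has label $m$, its relative Artin complex has girth at least $2m$, and for $m\ge4$ the rank three flag condition holds across it. This gives actions of large classes of Artin groups on CAT(0), CAT(−1) and injective complexes. We also verify the cross center condition of Goldman and Huang in type $A$ and in two further families.

## 1. Introduction

### 1.1. Main results

Let $A_\Lambda$ be the Artin group with Coxeter diagram $\Lambda$ and generating set $S$. The *Artin complex* $\Delta_\Lambda$ has a vertex of *type* $\hat s$ for each left coset of $A_{\hat s}=A_{S\setminus\{s\}}$. Its simplices are the families of cosets with a common element. For $\Lambda'\subset\Lambda$, the *relative Artin complex* $\Delta_{\Lambda,\Lambda'}$ is the full subcomplex on the types $\hat s$ with $s\in\Lambda'$.

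In [Hua24a, Hua26, HH26, GH26], conditions on short cycles in these complexes yield both the $K(\pi,1)$-conjecture and actions on non-positively curved spaces. A proof of the $K(\pi,1)$-conjecture has now been announced [Ope26a]. It does not supply these actions, and the cycle conditions remain hypotheses in [GH26]. We prove several of them in every rank.

A *bridge* is an edge of $\Lambda$ that lies on no cycle. A *bridge path* is an embedded path of bridges. For a bridge path $\Lambda'=v_1\cdots v_n$, order the vertices of $\Delta_{\Lambda,\Lambda'}$ by setting $x<y$ when they are adjacent, of types $\hat v_i,\hat v_j$ with $i<j$. A poset is *upward flag* if any three elements that are pairwise bounded above have a common upper bound.

**Main Theorem.** *Let $e=ab$ be a bridge with finite label $m$ in any Coxeter diagram $\Lambda$.*

1. *The graph $\Delta_{\Lambda,e}$ has girth at least $2m$.*
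2. *Let $Y$ be a vertex of $\Delta_\Lambda$ outside $\Delta_{\Lambda,e}$. If both ends of a non-backtracking path of length less than $m$ in $\Delta_{\Lambda,e}$ are adjacent to $Y$, then so is every vertex of the path.*
3. *If $m\ge4$ and $a'ab$ is a bridge path, then $\Delta_{\Lambda,a'ab}$ is upward flag.*

The braid relation shows that (1) is sharp. For $\Lambda=e$, (1) is the Appel–Schupp lemma [AS83]. In the language of [Hua26], it says that $e$ is $m$-solid. There, and in [Hua24a], edges of label at least $6$ in trees are shown to be $6$-solid under a 4-cycle hypothesis. Part (3) was proved for $B_3$ by Haettel [Hae24] and for $H_3$ by Huang [Hua24b].

**Theorem 1.1.** *Let $\Lambda'$ be a bridge path in $\Lambda$ with finite labels.*

1. *If the labels are $p,q$ with $1/p+1/q\le1/2$, then $\Delta_{\Lambda,\Lambda'}$ has an invariant CAT(0) metric. It can be taken CAT(−1) if the inequality is strict. The neighbors of any vertex outside $\Delta_{\Lambda,\Lambda'}$ span a convex subcomplex.*
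2. *If the labels are $p,q,r$ with $p,r\ge4$, then $\Delta_{\Lambda,\Lambda'}$ has an invariant injective metric.*

Say that $A_\Lambda$ *reduces* if it acts cocompactly on a CAT(0) complex, an injective complex, or the Bestvina complex of a Garside groupoid, with simplex stabilizers isomorphic to proper parabolic subgroups.

**Corollary 1.2.** *Let $\Lambda$ be connected with at least three vertices. Then $A_\Lambda$ reduces, except possibly when $\Lambda$ is a tree with labels at most $5$ in which any two edges of label at least $4$ are separated by at least two other edges.*

Goldman and Huang [GH26] reduce Artin groups further, assuming that *cross center 6-cycles* have quasi-centers in certain paths and tripods. For paths these are the following embedded cycles.

- In type $A_n$, they have type $\hat s\hat t_1\hat s\hat t_2\hat s\hat t$. Here $s$ is an interior vertex, $t_1,t_2$ are neighbors of $s$, and $t$ is an end of the path.
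- If one edge $ab$ has label $4$ or $5$ and all others have label $3$, they have type $\hat s\hat b\hat s\hat b\hat s\hat t$. Here $s$ is the end on the side of $a$, and $t$ is the end on the side of $b$.

A *quasi-center* is a common neighbor of the three vertices of type $\hat s$.

**Theorem 1.3.** *A cross center 6-cycle has a quasi-center in type $A_n$. In the second family it has one if $s=a$, and also if $s$ is adjacent to $a$ and $t=b$.*

**Corollary 1.4.** *Suppose $\Lambda$ has no induced subdiagram of type $D_4$, $F_4$, $H_4$ or $[3,5,3]$. Then every irreducible non-spherical parabolic subgroup of $A_\Lambda$ reduces. So $A_\Lambda$ has a non-positive curvature hierarchy in the sense of [GH26] ending in spherical Artin groups.*

These results fall short of the full hypothesis of [GH26]. We do not treat tripods, and we do not treat the remaining cases of the second family. Sections 3–5 use two results of the preprint [Ope26b], stated in Section 2. A companion paper verifying further cycle conditions is announced in [GH26]. We have not seen it, and it may overlap with Theorem 1.3.

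### 1.2. Discussion of proofs

We replace the edge $e$ by a path with $m-1$ vertices and labels $3$, attaching copies of the two sides of $e$ alternately. The resulting homomorphism is of the kind studied by Crisp [Cri99]. Haettel [Hae24] used such a homomorphism to deduce the flag condition for $B_n$ from the lattice property for $A_{2n-1}$, and we follow that idea.

A vertex of $\Delta_\Lambda$ now has several copies in the unfolded complex. Along a non-backtracking path, these copies behave like the intervals in a cyclically ordered set of $m$ points. Parts (1) and (2) follow by comparing their joins. For (3) we find the desired vertex in the unfolded complex and show that it comes from $\Delta_\Lambda$.

The type $A$ case of Theorem 1.3 is independent of this. It is a count of intersection points in a punctured disk.

### 1.3. Structure of the article

Section 2 collects the results we quote. Section 3 constructs joins. Sections 4 and 5 prove the Main Theorem. Section 6 treats type $A$, and Section 7 deduces the remaining statements.

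## 2. Preliminaries

We write $x\sim y$ if two vertices of $\Delta_\Lambda$ are equal or adjacent. The following facts are recorded in [Hua26, §2]; see also [vdL83, GP12, Hua24a].

**(F1)** We have $A_T\cap A_U=A_{T\cap U}$, and $\Delta_\Lambda$ is flag. The link of a simplex is the Artin complex of the diagram with its types deleted. It is the join of the Artin complexes of the components of that diagram.

**(F2)** Let $x\sim y\sim z$ have types $\hat s,\hat t,\hat u$. If $s$ and $u$ lie in different components of $\Lambda\setminus\{t\}$, then $x\sim z$.

**(F3)** If $p\sim y\sim q$ and $p\sim z\sim q$, there is a vertex $y'$ of the same type as $y$ with $y'\sim p,q,z$.

**(F4)** The complex $\Delta_{\Lambda,\Lambda'}$ is connected if $\Lambda'$ has at least two vertices. It is simply connected if $\Lambda'$ has at least three.

By (F2), the relation $<$ along a bridge path is a partial order.

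We also use the retraction $\pi_X:A_\Lambda\to A_X$ of [GP12, CP14, BP23], which is a map of sets. Take a word $z_1^{\varepsilon_1}\cdots z_k^{\varepsilon_k}$ and let $u_j$ be the image of $z_1\cdots z_j$ in the Coxeter group. Write $u_j=\alpha_j\beta_j$, with $\alpha_j\in W_X$ and $\beta_j$ shortest in $W_Xu_j$.

- If the reflection $u_{j-1}z_ju_{j-1}^{-1}$ is not in $W_X$, then $\alpha_j=\alpha_{j-1}$ and the $j$-th letter is deleted.
- Otherwise this reflection equals $\alpha_{j-1}t_j\alpha_{j-1}^{-1}$ with $t_j\in X$. Then $\alpha_j=\alpha_{j-1}t_j$, and the letter is replaced by $t_j^{\varepsilon_j}$.

The resulting element of $A_X$ depends only on the element represented by the word.

**Theorem 2.1** ([Ope26b, Theorem 1.1], [BP23]). *The intersection of two parabolic subgroups is parabolic. A parabolic subgroup contained in $A_T$ is conjugate in $A_T$ to $A_Z$ for some $Z\subset T$.*

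The second result of [Ope26b] concerns a categorical action. Let $\mathcal C$ be the product of one Temperley–Lieb–Jones category for each edge with finite label $n\ge4$. The factor for such an edge has simple objects $F_0,\dots,F_{n-2}$, with $F_1\otimes F_i=F_{i-1}\oplus F_{i+1}$, where undefined terms are omitted. Give an edge of label $3$ the object $\mathbf 1$, an edge of label $\infty$ the object $\mathbf 1\oplus\mathbf 1$, and any other edge the object $F_1$ of its factor.

Fix $c\in S$, and add a vertex $f$ joined in $S$ only to $c$, with label $3$. In [Ope26b, §2] a finite dimensional graded algebra is constructed. Among its indecomposable projectives are $P_{t,L}$, for $t\in S\cup\{f\}$ and $L$ simple in $\mathcal C$. The number of arrows between $(t,L)$ and $(t',L')$ is the multiplicity of $L$ in $D\otimes L'$, where $D$ is the object of the edge $tt'$. There are no arrows if $tt'$ is not an edge.

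**Theorem 2.2** ([Ope26b, §1.2 and §2]). *For $\alpha=(t,L)$ with $t\in S$, the twist $B_\alpha E=\operatorname{Cone}(P_\alpha\otimes\operatorname{Hom}(P_\alpha,E)\to E)$ is an autoequivalence of the bounded homotopy category of graded projectives.*

1. *Two twists commute if their indices are joined by no arrow. They satisfy the braid relation if their indices are joined by one arrow.*
2. *The assignment $t\mapsto\prod_LB_{t,L}$ defines an action $g\mapsto B_g$ of $A_\Lambda$. It commutes with the functors $T_H$ given by $P_{t,L}\mapsto P_{t,L\otimes H}$.*
3. *We have $B_gP_{f,L}\simeq P_{f,L}$ for every $L$ if and only if $g\in A_{\hat c}$.*

## 3. Joins along bridge paths

For a common neighbor argument we need an element whose fixed set is the star of a given vertex. Fix $s\in S$. Let $\Lambda^+$ be $\Lambda$ together with a vertex $f$ joined only to $s$, with label $\infty$. We identify $\Delta_\Lambda$ with the link in $\Delta_{\Lambda^+}$ of the vertex $o=A_\Lambda$. Write $A^+=A_{\Lambda^+}$. For a vertex $p=gA^+_{\hat s}$, put $f_p=gfg^{-1}$.

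**Lemma 3.1.** *A vertex $z\in\Delta_{\Lambda^+}$ of type other than $\hat f$ is fixed by $f_p$ if and only if $z\sim p$.*

*Proof.* We may assume that $p$ is the coset $V=A^+_{\hat s}=A_{S\setminus\{s\}}\times\langle f\rangle$. Write $z=kA^+_{\hat t}$. If $z\sim p$, we can take $k\in V$, and then $f$ fixes $z$.

Conversely, suppose $k^{-1}fk\in A^+_{\hat t}$. Consider the Bass–Serre tree of $A^+=A_\Lambda*_{A_{S\setminus\{s\}}}V$. Edge stabilizers have exponent sum zero in $f$, so $f$ fixes only the vertex $V$.

The group $A^+_{\hat t}$ is generated by elements fixing an end of the base edge. So the $A^+_{\hat t}$-translates of that edge form a subtree. This subtree contains the unique fixed point $k^{-1}V$ of $k^{-1}fk$. Hence $V\cap kA^+_{\hat t}\neq\emptyset$. ∎

**Proposition 3.2.** *Let $v_1\cdots v_n$ be a bridge path. Let $p\ne q$ be vertices of type $\hat v_1$ with a common upper bound. Let $i$ be the least index for which they have an upper bound $y$ of type $\hat v_i$. Then $y$ is the only such upper bound, and $y\sim z$ for every vertex $z$ with $z\sim p,q$.*

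*Proof.* The last assertion follows from uniqueness and (F3). Let $y'$ be another common neighbor of type $\hat v_i$. We work in $\Delta_{\Lambda^+}$ with $s=v_1$, and show that $y'=y$.

Let $Q$ be the intersection of the stabilizers of $y$ and $y'$. It contains $f_p$ and $f_q$ by Lemma 3.1. By Theorem 2.1, after a translation we may assume that $y=A^+_{\hat v_i}$ and $Q=A_Z$. Write $c_j=A^+_{\hat v_j}$.

The exponent sum in $f$ shows that $f\in Z$. Suppose $v_j\notin Z$ for some $j<i$. Then $f_p$ and $f_q$ fix $c_j$, so $c_j\sim p,q$. By (F3), some vertex of type $\hat v_j$ in the link of $o$ has the same property. This contradicts $p\ne q$ if $j=1$, and the choice of $i$ if $j>1$.

Thus $f,v_1,\dots,v_{i-1}$ all fix $y'$. In particular $y'\sim c_1$ by Lemma 3.1.

*The case $i=2$.* Let $X$ be the vertex set of the component of $\Lambda\setminus\{v_1\}$ containing $v_2$, and let $X_0=X\setminus\{v_2\}$. As $y'\sim c_1$, we have $y'=hy$ with $h\in A_X$. Since $v_1$ fixes $y'$,
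$$h^{-1}v_1h\in A^+_{\hat v_2}\cap A_{X\cup\{v_1\}}=A_{X_0}\times\langle v_1\rangle .$$
So $v_1h=hh_0v_1^k$ for some $h_0\in A_{X_0}$ and some integer $k$.

Apply $\pi_X$. The right side gives $hh_0$. On the left side the first letter is deleted, and every later reflection lies in $v_1W_Xv_1$. As $W_X\cap v_1W_Xv_1=W_{X_0}$, induction along the word gives $\alpha_j\in W_{X_0}$ for all $j$, and $t_j\in X_0$ for each letter that is kept. Hence $hh_0\in A_{X_0}$, and $y'=y$.

*The general case.* Suppose $y'\sim c_j$ with $j<i$. Since $v_j$ fixes $y'$, we also have $y'\sim v_jc_j$. The distinct vertices $c_j$ and $v_jc_j$ are both adjacent to $c_{j+1}$. The case $i=2$, applied to the bridge $v_jv_{j+1}$ of $\Lambda^+$, gives $y'\sim c_{j+1}$. By induction $y'\sim c_i=y$, so $y'=y$. ∎

We call $y$ the *join* of $p$ and $q$. In particular, in a tree every 4-cycle with alternating types has a center, as conjectured in [Hua24a].

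**Corollary 3.3.** *Let $uv w$ be three vertices of a bridge path, in this order, with $vw$ an edge. Let $p\not\sim q$ have types $\hat u,\hat v$ and a common neighbor $y$ of type $\hat w$. Then $y$ is unique, and $y\sim z$ whenever $z\sim p,q$.*

*Proof.* Suppose $y'\ne y$ is another such neighbor. Then $q$ is the join of $y$ and $y'$ along the reversed edge $wv$. So $q\sim p$ by Proposition 3.2, a contradiction. Now apply (F3). ∎

Thus, along a bridge path with three vertices, any two incomparable vertices $p,q$ with an upper bound have a least upper bound $p\vee q$. It is equal or adjacent to every common neighbor of $p$ and $q$. In particular this poset is bowtie free.

## 4. Unfolding an edge

Let $e=ab$ be a bridge with label $m<\infty$. By (F1) we may assume that $\Lambda$ is connected. Let $\Lambda_a$ and $\Lambda_b$ be the two sides of $e$.

For $1\le i\le m-1$, let $\Lambda^{(i)}$ be a copy of $\Lambda_a$ if $i$ is odd and of $\Lambda_b$ if $i$ is even. Write $c^{(i)}$ for the copy of a vertex $c$, and $v_i$ for the copy of $a$ or $b$. Form $\tilde\Lambda$ from the disjoint union of the $\Lambda^{(i)}$ by joining each $v_i$ to $v_{i+1}$ with label $3$. Then $v_1\cdots v_{m-1}$ is a bridge path.

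Put $\varphi(c)=\prod_ic^{(i)}$. The products of the odd and of the even generators of the braid group on $m$ strands satisfy the relation of length $m$ [BS72]. The other relations hold copy by copy. So $\varphi:A_\Lambda\to A_{\tilde\Lambda}$ is a homomorphism.

For a vertex $p=gA_{\hat c}$ and $i$ of the appropriate parity, let $p^{(i)}$ be the vertex of type $\widehat{c^{(i)}}$ containing $\varphi(g)$. It is well defined, and $p\sim q$ implies $p^{(i)}\sim q^{(j)}$.

**Lemma 4.1.** *Let $y$ have type $\hat b$ and let $i$ be odd. Let $\sigma$ be the simplex spanned by those of $y^{(i-1)},y^{(i+1)}$ that are defined. Then $p\mapsto p^{(i)}$ is an isomorphism from the part of $\operatorname{lk}(y)$ with types in $\Lambda_a$ onto the part of $\operatorname{lk}(\sigma)$ with types in $\Lambda^{(i)}$. The same holds with $a$ and $b$ exchanged and $i$ even.*

*Proof.* Take $y=A_{\hat b}$. By (F1), the two complexes are $\Delta_{\Lambda_a}$ and $\Delta_{\Lambda^{(i)}}$. For $g\in A_{\Lambda_a}$, the element $\varphi(g)$ acts on the second through its $i$-th factor, which is the copy of $g$. ∎

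**Lemma 4.2.** *Let $p_0,p_1,\dots$ be a non-backtracking path in $\Delta_{\Lambda,e}$ with $p_0$ of type $\hat a$. Then*
$$p_0^{(1)}\sim p_k^{(k+1)}\quad(0\le k\le m-2),\qquad p_0^{(1)}\not\sim p_k^{(k-1)}\quad(2\le k\le m).$$

*Proof.* The first relation follows from (F2) by induction on $k$. For the second, note that $p_{k-2}^{(k-1)}\ne p_k^{(k-1)}$, by Lemma 4.1 applied at $p_{k-1}$. This settles $k=2$.

For $k\ge3$, these two vertices have join $p_{k-1}^{(k-2)}$ along the edge $v_{k-1}v_{k-2}$. The vertex $p_0^{(1)}$ is adjacent to the first of them. If it were also adjacent to the second, Proposition 3.2 would give $p_0^{(1)}\sim p_{k-1}^{(k-2)}$. This is excluded by induction. ∎

*Proof of Main Theorem (1).* The graph is bipartite. Suppose it has an embedded cycle $p_0p_1\cdots p_{2\ell-1}$ with $\ell\le m-1$ and $p_0$ of type $\hat a$. Lemma 4.2 with $k=\ell+1$ gives $p_0^{(1)}\not\sim p_{\ell+1}^{(\ell)}$.

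In the other direction around the cycle, $p_{\ell+1}$ is reached after $\ell-1$ steps. So the same lemma gives $p_0^{(1)}\sim p_{\ell+1}^{(\ell)}$, a contradiction. ∎

*Proof of Main Theorem (2).* By symmetry, assume that the type of $Y$ lies in $\Lambda_b\setminus\{b\}$. We induct on the length $L$ of the path $p_0\cdots p_L$. If an end has type $\hat b$, the next vertex is adjacent to $Y$ by (F2), and we are done by induction. So assume that both ends have type $\hat a$. Then $L$ is even, and we may assume $2\le L\le m-1$.

By Lemma 4.2, we have $p_0^{(1)}\not\sim p_L^{(L-1)}$, and both are adjacent to $p_{L-1}^{(L)}$. Both are also adjacent to $Y^{(L)}$. Hence $p_{L-1}^{(L)}\sim Y^{(L)}$, by Corollary 3.3, or by Proposition 3.2 when $L=2$. Lemma 4.1 at $p_L$ gives $p_{L-1}\sim Y$, and we finish by induction. ∎

We also need one borderline case.

**Lemma 4.3.** *Let $m=4$, and let the type of $Y$ lie in $\Lambda_b\setminus\{b\}$. Then Main Theorem (2) also holds for paths of length $4$ whose ends have type $\hat a$.*

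*Proof.* By Lemma 4.2 we have $p_0^{(1)}\not\sim p_4^{(3)}$, so $p_0^{(1)}\neq p_4^{(1)}$. Both of these vertices are adjacent to $p_2^{(3)}$. Let $\omega$ be their join along $v_1v_2v_3$. Then $\omega\sim p_2^{(3)}$ and $\omega\sim Y^{(2)}$.

Either $\omega=p_2^{(3)}$, or $\omega$ has type $\hat v_2$ and (F2) applies. In both cases $Y^{(2)}\sim p_2^{(3)}$.

Now $p_3^{(2)}$ is the join of $p_2^{(3)}$ and $p_4^{(3)}$ along $v_3v_2$. So $p_3^{(2)}\sim Y^{(2)}$, and $p_3\sim Y$ by Lemma 4.1. The remaining path has length $3$. ∎

## 5. The flag condition

In this section $m\ge4$. We first show that a single copy determines a vertex.

**Proposition 5.1.** *If $p$ and $q$ have the same type and $p^{(i)}=q^{(i)}$, then $p=q$.*

*Proof.* Let the type be $\hat c$. We must show that if $\varphi(g)\in A_{\tilde\Lambda\setminus\{c^{(i)}\}}$, then $g\in A_{\hat c}$.

Use Theorem 2.2 for this $c$. Write the simple objects of $\mathcal C$ as $F_{j-1}\boxtimes L'$, where the first factor belongs to $e$ and $1\le j\le m-1$. Put
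$$B_{t,j}=\prod_{L'}B_{t,\,F_{j-1}\boxtimes L'} .$$
Call $(t,j)$ *admissible* if $t^{(j)}$ is a vertex of $\tilde\Lambda$.

The admissible $B_{t,j}$ satisfy the relations of $A_{\tilde\Lambda}$. Indeed, over an edge of $\tilde\Lambda$ with finite label $n$, the arrows form disjoint paths with $n-1$ vertices. Over a non-edge there are no arrows. So Theorem 2.2 (1) applies as in the definition of $\varphi$.

No arrow joins an admissible index to a non-admissible one. Therefore $B_g$ is the action of $\varphi(g)$ composed with a word in the non-admissible twists.

Let $L=F_{i-1}\boxtimes\mathbf 1$. Of all the indices of twists, only $(c,L)$ is joined by an arrow to $(f,L)$. All other twists fix $P_{f,L}$. By the hypothesis on $\varphi(g)$, we get $B_gP_{f,L}\simeq P_{f,L}$.

Apply $T_{L^*}$. Then $B_g$ fixes $P_{f,L\otimes L^*}$, which has $P_{f,\mathbf 1}$ as a summand. By Krull–Schmidt, $B_gP_{f,\mathbf 1}\simeq P_{f,H}$ for some simple $H$. Twists do not change the coefficients of the $[P_{f,H}]$ in the Grothendieck group, so $H=\mathbf 1$.

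Applying the functors $T_H$, we see that $B_g$ fixes every $P_{f,H}$. Theorem 2.2 (3) gives $g\in A_{\hat c}$. ∎

*Proof of Main Theorem (3).* Let $p_1,p_2,p_3$ be pairwise bounded above. If two of them are comparable, there is nothing to prove. So assume they are pairwise incomparable. Their types are then $\hat a'$ or $\hat a$.

Each pair lies below a vertex $y$ of type $\hat b$. Passing through $y^{(2)}$ and using (F2), we get
$$p_j^{(1)}\sim p_k^{(3)}\qquad\text{for all }j,k.\tag{5.1}$$

Put $u=p_1\vee p_2$ and $v=p_1\vee p_3$. For $i\in\{1,3\}$, let $u^{[i]}=u^{(i)}$ if $u$ has type $\hat a$, and let $u^{[i]}=u^{(2)}$ if $u$ has type $\hat b$. Define $v^{[i]}$ in the same way.

**Claim.** The vertex $u^{[i]}$ is the join of $p_1^{(i)}$ and $p_2^{(i)}$ along the bridge path $a'^{(i)}v_iv_2$.

Choose $y\ge u$ of type $\hat b$. By Lemma 4.1, the two vertices are incomparable. Their join $\eta$ satisfies $\eta\le u^{[i]}$. If $\eta$ has type $\hat v_2$, then $\eta=u^{[i]}$.

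Otherwise $\eta$ has type $\hat v_i$, and it is adjacent to every copy of $y$. By Lemma 4.1, $\eta=w^{(i)}$ for an upper bound $w$ of $p_1,p_2$ of type $\hat a$. Then $w=u$. This proves the Claim, and the same holds for $v$.

A join is equal or adjacent to all common neighbors. So (5.1) gives $u^{[1]}\sim p_k^{(3)}$ for all $k$, and then $u^{[1]}\sim v^{[3]}$. In the same way, $v^{[1]}\sim u^{[3]}$.

If $u=v$, we are done. Otherwise we find a vertex $\omega$ of type $\hat v_2$ with
$$\omega\sim u^{[1]},\,u^{[3]},\,v^{[1]},\,v^{[3]}.$$
If $u$ or $v$ has type $\hat b$, take its second copy. If both have type $\hat a$, then $u^{(1)}\ne v^{(1)}$ and $u^{(3)}\ne v^{(3)}$ by Proposition 5.1. The join of $u^{(1)}$ and $v^{(1)}$ along $v_1v_2v_3$ lies below both $u^{(3)}$ and $v^{(3)}$. So it has type $\hat v_2$, and we take it for $\omega$.

There is a vertex $y\ge u$ of type $\hat b$ with $y^{(2)}=\omega$. If $u$ has type $\hat b$, take $y=u$. Otherwise use Lemma 4.1 at $u$. Likewise there is $y'\ge v$ with $y'^{(2)}=\omega$. By Proposition 5.1, $y=y'$. This vertex bounds $p_1,p_2,p_3$. ∎

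## 6. Six-cycles in type $A$

Let $\Sigma$ be a rectangle with $n+1$ punctures. A *cut curve* is an isotopy class of embedded arcs from the top side to the bottom side, with endpoints free to slide. Its *rank* is the number of punctures on its left. We write $x\le y$ if $x$ can be drawn to the left of $y$.

By work of Crisp and McCammond (see [Hae24]), the cut curves of ranks $1,\dots,n$ form the vertex poset of the Artin complex of type $A_n$. Together with ranks $0$ and $n+1$, they form a lattice.

**Proposition 6.1.** *Let $Y$ have rank $n$, and let $z\not\le Y$ have rank $j<n$. Let $y_1\ne y_2$ have rank $j+1$ and lie above $z$. Suppose that for $i=1,2$ there is $x_i\le y_i\wedge Y$ of rank $j$. Then $z\wedge Y$ has rank $j-1$.*

*Proof.* Give $\Sigma$ a hyperbolic metric with geodesic sides, right-angled corners, and cusps at the punctures. Represent cut curves by geodesics orthogonal to the boundary.

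Let $\beta$ be the geodesic ray, orthogonal to the right side, that runs to the puncture on the right of $Y$. A cut curve lies below $Y$ exactly when it misses $\beta$. Put $N(x)=|x\cap\beta|$. Then $N(z)>0$.

*Step 1: comparing $N(z)$ with $N(y_i)$.* Fix $i$, and write $x=x_i$ and $y=y_i$. The region between $x$ and $y$ is a once-punctured rectangle. Let $\varepsilon$ be an embedded ray in it from $y$ to the puncture. Let $k$ be the least number of points in which a ray isotopic to $\varepsilon$, on the left of $y$, meets $z$.

Since $\beta$ misses $x$, each component of $\beta$ on the left of $y$ lies in this rectangle. It is either a ray isotopic to $\varepsilon$, or an arc from $y$ to $y$ around the puncture.

An arc of the second kind cuts off a once-punctured disk. This disk contains a copy of $\varepsilon$ that crosses each chord of $z$ in the disk at most once. So the arc meets $z$ at least $2k$ times. Summing over components,
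$$N(z)\ge k\,N(y).$$

If $k=0$, then $x=z$, which is impossible. If $k=1$, then $\varepsilon$ crosses $z$ once and ends on its left. Let $w$ be the frontier of a neighborhood of the union of $\varepsilon$ and the region to the right of $z$. Then $w$ has rank $j-1$, and it lies below both $z$ and $x$. So $w\le z\wedge Y$, and we are done.

We may therefore assume that $N(z)\ge2N(y_i)$ for both $i$.

*Step 2: counting.* At each point of $z\cap\beta$, follow $\beta$ to the right of $z$ until it returns to $z$ or ends. Call the point *$i$-captured* if this subarc misses $y_i$.

Send each point that is not $i$-captured to the first point of $y_i$ on its subarc. This map is injective. So at least $N(z)-N(y_i)\ge N(z)/2$ points are $i$-captured.

The first point of $\beta$ on $z$ is captured for neither $i$, because its subarc reaches the right side of $\Sigma$. Hence some point is captured for both.

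The subarc at that point lies in the once-punctured rectangle between $z$ and $y_i$. It either ends at the puncture or goes around it. In both cases it determines $y_i$: take the frontier of a neighborhood of the union of the region left of $z$, the subarc, and the punctured disk it encloses, if any. So $y_1=y_2$, a contradiction. ∎

## 7. Non-positive curvature

*Proof of Theorem 1.1.* Write $X=\Delta_{\Lambda,\Lambda'}$. It is simply connected by (F4).

(1) Let $\Lambda'=abc$, with $p=m_{ab}$ and $q=m_{bc}$. Make each triangle Euclidean or hyperbolic, with angles $\pi/q$, $\pi/2$, $\pi/p$ at the vertices of types $\hat a,\hat b,\hat c$.

Links of type $\hat b$ are complete bipartite by (F1). The other links have girth at least $2q$ and $2p$, by Main Theorem (1) applied to $\Lambda\setminus\{a\}$ and $\Lambda\setminus\{c\}$. The link condition [BH99, II.5] gives the curvature bound.

The neighbors in $X$ of a vertex $Y\notin X$ span a connected subcomplex, by (F1) and (F4). In each vertex link, this subcomplex contains every geodesic of length less than $\pi$ between two of its points. This follows from Main Theorem (2), or from (F1) in the complete bipartite case. So the subcomplex is locally convex, and hence convex [BH99, II.4.14].

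(2) By Haettel's criterion [Hae24], the orthoscheme $\ell^\infty$ metric on $X$ is injective provided that two conditions hold for each vertex $x$. The poset $X_{\ge x}$ must be bowtie free and upward flag, and $X_{\le x}$ must satisfy the dual conditions.

If $x$ is minimal, $X_{>x}$ is the relative Artin complex of a bridge path with labels $q,r$. It is bowtie free by Section 3 and upward flag by Main Theorem (3). Both properties pass to $X_{\ge x'}$ for $x'>x$. The dual conditions follow by reversing the path. ∎

*Proof of Corollary 1.2.* By Proposition 3.2, the hypothesis of [Hua26, Theorem 1.3] always holds. So $A_\Lambda$ reduces if $\Lambda$ contains a cycle. If $\Lambda$ has a label $\infty$, use the Bass–Serre tree of the corresponding splitting.

Otherwise $\Lambda$ is a tree with finite labels. If it is not one of the stated exceptions, it contains a path as in Theorem 1.1. ∎

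*Proof of Theorem 1.3.* Write the cycle as $x_1y_1zy_2x_2Y$, where $x_1,z,x_2$ have type $\hat s$ and $Y$ has type $\hat t$.

In type $A_n$, we may assume by symmetry that $Y$ has rank $n$. Let $j$ be the rank of $z$, so that $2\le j\le n-1$. If $z\le Y$, then $Y$ is a quasi-center. Suppose $z\not\le Y$.

- If $y_1,y_2<z$, then both equal $z\wedge Y$. This is impossible, as the cycle is embedded.
- If $y_1<z<y_2$, then $y_1\le y_2\wedge Y=x_2$. So $y_1$ is a quasi-center. The case $y_2<z<y_1$ is symmetric.
- If $z<y_1,y_2$, then $w=z\wedge Y$ has rank $j-1\ge1$ by Proposition 6.1. Since $w\le y_i\wedge Y=x_i$, it is a quasi-center.

Now consider the second family. Suppose $s=a$. If $t=b$, no such cycle exists, by Main Theorem (1). Otherwise $Y\sim z$, by Main Theorem (2) for label $5$ and by Lemma 4.3 for label $4$. If $s$ is adjacent to $a$ and $t=b$, apply Main Theorem (3). ∎

*Proof of Corollary 1.4.* Let $\Lambda_0\subset\Lambda$ be a connected non-spherical induced subdiagram. If it has two vertices, its label is $\infty$ and we use the Bass–Serre tree.

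Otherwise we apply [GH26, Theorem 1.5] and the geometric statement following it. Call a diagram of *type EFH* if it is a tripod with all labels $3$, possibly with trivial arms, or a path with one label $4$ or $5$ and all others $3$. The cited theorem says that $A_{\Lambda_0}$ reduces, provided that $\Lambda_0$ is not of type EFH and each induced EFH subdiagram satisfies two conditions: alternating 4-cycles have centers, and cross center 6-cycles have quasi-centers.

By our hypothesis, the only induced EFH subdiagrams of $\Lambda$ have type $A_n$, $B_n$, $I_2(5)$ or $H_3$. These are spherical, so $\Lambda_0$ is not among them. The 4-cycle condition holds by Proposition 3.2.

Theorem 1.3 covers all their cross center 6-cycles, except those of $B_n$ in which $s$ is the end far from the edge of label $4$. For these, the required statement is Haettel's theorem that the Artin complex of type $B_n$ is upward flag [Hae24]. ∎
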